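# The Auslander conjecture in signature (4,3)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no affine crystallographic group in dimension seven has linear part Zariski dense in SO(4,3) or in the split group G₂. This answers two questions of Abels, Margulis and Soifer. We deduce that every closed complete flat pseudo-Riemannian manifold of dimension at most seven has virtually polycyclic fundamental group.

## 1. Introduction

A subgroup $\Gamma\subset\mathrm{Aff}(\mathbb R^n)$ is *crystallographic* if it acts properly discontinuously and cocompactly. We write $L(\Gamma)$ for its linear part. The Auslander conjecture [Au] states that every crystallographic group is virtually solvable, or equivalently virtually polycyclic.

The conjecture is known in the following cases.

- **Dimension at most 6.** Dimension 3 is due to Fried and Goldman [FG], dimension at most 5 to Tomanov [To], and dimension at most 6 to Abels, Margulis and Soifer [AMS20].
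- **Small rank.** It holds if all simple factors of a Levi subgroup of the Zariski closure have real rank at most one. This is due to Soifer and Tomanov, extending work of Grunewald and Margulis; see [To].
- **Signatures $(p,0)$, $(p,1)$, $(p,2)$.** It holds if $L(\Gamma)$ preserves a form of one of these signatures, by Bieberbach, Goldman–Kamishima [GK] and Abels–Margulis–Soifer [AMS11] respectively.

The first open signature is therefore $(4,3)$. Here the two usual obstructions both fail. Cohomological dimension gives no contradiction, since the symmetric spaces of SO(4,3) and G₂ have dimensions 12 and 8. Properness alone gives none either, since there are proper actions with linear part Zariski dense in SO(4,3) [AMS02]. Abels, Margulis and Soifer pose the cases of SO(4,3) and G₂ as open problems, which they regard as essential for further progress [AMS20, §7]. We settle both.

**Theorem A.** *There is no crystallographic group $\Gamma\subset\mathrm{Aff}(\mathbb R^7)$ whose linear part is Zariski dense in $\mathrm{SO}(4,3)$ or in the split group $G_2\subset \mathrm{SO}(4,3)$.*

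**Theorem B.** *Let $\Gamma\subset\mathrm{Aff}(\mathbb R^7)$ be crystallographic. If $L(\Gamma)$ preserves a nondegenerate quadratic form, or acts irreducibly, then $\Gamma$ is virtually polycyclic.*

Taking products with flat tori gives the statement on manifolds in the abstract. We do not prove the conjecture for all reducible linear parts in dimension seven, nor in higher signatures.

**Method.** The starting point is the key idea of Choi, Drumm and Goldman [CDG, §4]. In $\mathbb R^{2,1}$, they show that positivity of the Margulis invariants confines the directions in which orbits escape to certain half great circles, determined by the limit set of the linear part. They use the remaining directions to attach a boundary to the quotient. For a cocompact action, however, the translates of a compact set escape in every direction.

In §3 we prove a confinement inequality in $\mathbb R^{4,3}$ that needs no hyperbolicity assumption on the linear part. In §§4–5 we combine it with an Euler class computation. This forces sequences in $L(\Gamma)$ with only one unbounded singular value, and these do not exist in G₂. For SO(4,3) we show in §6 that the limit points so obtained come in connected families, yet lie in a totally disconnected set. This leads to a contradiction. Theorem B is deduced in §7.

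## 2. Spinors

Let $V=\mathbb R^7$ carry a symmetric form $(\cdot,\cdot)$ of signature $(4,3)$, and put $q(v)=(v,v)$. Fix an orthogonal splitting $V=P\oplus N$, with $P$ positive and $N$ negative definite. Put $x\cdot y=(x_P,y_P)-(x_N,y_N)$. This is a Euclidean product, with norm $|\cdot|$ and unit sphere $\mathbb S^6$.

The spin module $S\cong\mathbb R^8$ has a symmetric form $\langle\cdot,\cdot\rangle$ of signature $(4,4)$ and an action of $V$ satisfying
$$v^2=q(v),\qquad \langle vs,t\rangle=-\langle s,vt\rangle .$$
For example, let the imaginary split octonions act on the split octonions by left multiplication. Vectors of $V$ send null spinors to null spinors. Give $S$ a Euclidean product for which $P$ acts by symmetric matrices and $N$ by skew matrices.

Let $H\subset \mathrm{GL}(S)$ be the identity component of $\mathrm{Spin}(4,3)$. Its Lie algebra $\mathfrak h$ is spanned by the commutators $[v,w]$. The group $H$ preserves $\langle\cdot,\cdot\rangle$ and acts on $V$ by $g(v)=gvg^{-1}$, with $H/\pm1=\mathrm{SO}_0(4,3)$. Let $K\subset H$ be the stabilizer of $P$. It preserves both Euclidean products.

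An *adapted frame* consists of Euclidean orthonormal bases $p_0,\dots,p_3$ of $P$ and $n_1,n_2,n_3$ of $N$ such that
$$p_0(p_1n_1)(p_2n_2)(p_3n_3)=1\quad\text{on } S.$$
For any orthonormal bases this product is $\pm1$, so the condition only fixes the sign of $p_0$.

The commuting involutions $p_in_i$ split $S$ into eight lines $S_\varepsilon$, with $\varepsilon\in\{\pm\}^3$. Put $e_{\pm i}=p_i\mp n_i$. The Clifford relations give the following facts.

- $S_\varepsilon$ pairs nontrivially only with $S_{-\varepsilon}$.
- $p_0$ acts on $S_\varepsilon$ by $\varepsilon_1\varepsilon_2\varepsilon_3$.
- $e_{\pm i}$ kills $S_\varepsilon$ if $\varepsilon_i=\pm$. Otherwise it maps $S_\varepsilon$ onto the line with $\varepsilon_i$ reversed.
- $a_\mu=\exp(\frac12\sum\mu_ip_in_i)$ acts on $S_\varepsilon$ by $e^{\varepsilon\cdot\mu/2}$ and on $e_{\pm i}$ by $e^{\pm\mu_i}$.

Every element of $H$ has a Cartan decomposition $ka_\mu k'$ with $k,k'\in K$ and $\mu_1\ge\mu_2\ge\mu_3\ge0$. Suppose that $g_j/\|g_j\|\to B\in\mathrm{End}(S)$ with $g_j\in H$. After passing to a subsequence, exactly $r$ of the $\mu_i(g_j)$ tend to infinity and the others converge. By the facts above,
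$$E(B):=\{v\in V: vB=0\}$$
is isotropic of dimension $r$. The image $BS=\{s:E(B)s=0\}$ has dimension $2^{3-r}$, and it is isotropic if $r\ge1$.

Define the antisymmetric product $s\times t\in V$ by $(s\times t,v)=\langle vs,t\rangle$.

An endomorphism of $S$ is *proximal* if it has a unique eigenvalue of maximal modulus and this eigenvalue is simple. An element $g\in H$ is proximal exactly when its hyperbolic Jordan part is conjugate to some $a_\lambda$ with $\lambda_1\ge\lambda_2\ge\lambda_3>0$. In that case let $s_g^\pm$ be dominant eigenvectors of $g^{\pm1}$. They are null. Put
$$\nu_g=\frac{s_g^+\times s_g^-}{\langle s_g^+,s_g^-\rangle}.$$
For $g=a_\lambda$ this vector is $p_0$. In general $\nu_g$ is a unit vector fixed by $g$, and $\nu_gs_g^+=s_g^+$. The expanding subspace $\xi_g\subset V$ of $g$ is the annihilator of $s_g^+$, and $\xi_g^\perp=\xi_g\oplus\mathbb R\nu_g$. If $\Pi_g$ is the spectral projection onto $\mathbb Rs_g^+$, then
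$$(v,\nu_g)=\operatorname{tr}(v\,\Pi_g)\qquad(v\in V).\tag{1}$$

## 3. Positivity at infinity

In §§3–6 we suppose that $\Gamma$ is a counterexample to Theorem A. After passing to finite index, $L(\Gamma)\subset\mathrm{SO}_0(4,3)$. Let $\widetilde\Gamma\subset H$ be the preimage of $L(\Gamma)$.

In the case of SO(4,3), put $S_0=S$. In the case of G₂, the module $S$ splits as $7+1$, so the lift of G₂ fixes a non-null spinor $o$. In this case put $S_0=o^\perp$. In both cases $S_0$ is nondegenerate and irreducible, and the Zariski closure of $\widetilde\Gamma$ is transitive on the null lines of $S_0$.

Zariski dense subgroups of semisimple groups contain $\mathbb R$-regular elements [BL]. So $\widetilde\Gamma$ contains an element $h_0$ conjugate to $ma_\lambda$, where $\lambda_1>\lambda_2>\lambda_3>0$ and $m$ acts by a sign on each $S_\varepsilon$. Define
$$\Lambda=\overline{\mathbb R\,\widetilde\Gamma s_{h_0}^+}\subset S_0,\qquad 
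\mathcal B=\overline{\{g/\|g\|:g\in\widetilde\Gamma\}}\subset \mathrm{End}(S).$$

The cone $\Lambda$ is Zariski dense in the null cone of $S_0$, which is an irreducible quadric. We have $B\Lambda\subset\Lambda$ for all $B\in\mathcal B$. Iterating a proximal $g\in\widetilde\Gamma$ shows that $s_g^\pm\in\Lambda$. Considering the products $fh_0^nf'$ with $f,f'\in\widetilde\Gamma$, we obtain:
$$\text{for } s,t\in\Lambda,\text{ the map } s\langle\cdot,t\rangle \text{ is a limit of multiples of elements of }\widetilde\Gamma.\tag{2}$$

Suppose that $L(\gamma)$ has a proximal lift $g$. The *Margulis invariant* of $\gamma\in\Gamma$ is
$$\alpha(\gamma)=(\gamma x-x,\nu_g).$$
It is independent of $x\in V$ and invariant under conjugation in $\Gamma$. The map $\gamma$ preserves a line, its axis, and translates it by $\alpha(\gamma)\nu_g$. The next lemma is Margulis's opposite sign lemma [M83, AMS02]. We include its proof.

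**Lemma 1.** *All these invariants are nonzero and have the same sign.*

*Proof.* If $\alpha(\gamma)=0$, then an element of infinite order has a fixed point, which is impossible.

Suppose that $\alpha(\gamma)\alpha(\delta)<0$, and let $g,h$ be lifts of the linear parts. After conjugating $\delta$, we may assume $\langle s_g^+,s_h^+\rangle\ne0$. Then $\xi_g\cap\xi_h=0$, since the kernel in $S$ of a nonzero null vector is isotropic. Hence the affine subspaces $\mathrm{axis}(\gamma)+\xi_g$ and $\mathrm{axis}(\delta)+\xi_h$ meet in a line $x+\mathbb R\nu$, where
$$\nu=\frac{s_g^+\times s_h^+}{\langle s_g^+,s_h^+\rangle},\qquad (\nu,\nu_g)=1,\quad(\nu,\nu_h)=-1 .$$

For $n\ge0$ put $x_n=x+n\alpha(\gamma)\nu$ and $m_n=\lfloor-n\alpha(\gamma)/\alpha(\delta)\rfloor$. Since $g^{-1}$ contracts $\xi_g$ and $h^{-1}$ contracts $\xi_h$, both $\gamma^{-n}x_n$ and $\delta^{-m_n}x_n$ are bounded. By properness, $\delta^{-m_n}\gamma^n$ takes finitely many values. So $\gamma^a=\delta^b$ for some $a,b>0$. Then the null spinors $s_g^+$ and $s_h^+$ are proportional, a contradiction. ∎

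Conjugating $\Gamma$ by $x\mapsto -x$ if necessary, we assume $\alpha>0$.

**Definition.** A pair $(d,B)\in\mathbb S^6\times\mathcal B$ is *positive* if
$$\langle Bs,t\rangle\,\langle dBs,t\rangle\ge0\qquad\text{for all }s,t\in\Lambda.\tag{3}$$

The positive pairs form a compact set. After renormalization, this set is invariant under $(d,B)\mapsto(f(d),fB)$ for $f\in\widetilde\Gamma$. The following is our version of the confinement in [CDG].

**Proposition 2.** *Let $y_j=\gamma_jx_j$, where $\gamma_j\in\Gamma$, the $x_j$ are bounded, and $|y_j|\to\infty$. Let $g_j$ lift $L(\gamma_j)$. If $y_j/|y_j|\to d$ and $g_j/\|g_j\|\to B$, then $(d,B)$ is positive.*

*Proof.* Let $\delta\in\Gamma$ be such that $Bf$ is proximal, where $f$ lifts $L(\delta)$. Then $g_jf$ is proximal for large $j$, and $\Pi_{g_jf}$ converges to the dominant spectral projection $\Pi_{Bf}$. By (1), the vectors $\nu_{g_jf}$ converge. Evaluating the Margulis invariant at $\delta^{-1}x_j$ gives
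$$0<\alpha(\gamma_j\delta)=(y_j-\delta^{-1}x_j,\ \nu_{g_jf}).$$
Dividing by $|y_j|$ and passing to the limit, we get $\operatorname{tr}(d\,\Pi_{Bf})\ge0$.

Now take $s,t\in\Lambda$ with $\langle Bs,t\rangle\neq0$. By (2) we can let multiples of $f$ tend to $s\langle\cdot,t\rangle$. The corresponding multiples of $Bf$ tend to the proximal map $Bs\langle\cdot,t\rangle$. In the limit, $\langle dBs,t\rangle/\langle Bs,t\rangle\ge0$. ∎

**Lemma 3.** *If $(d,B)$ is positive, then $B$ is singular and $BS=BS_0\subset S_0$. If equality holds in (3) for all $s,t\in\Lambda$, then $d\in E(B)$.*

*Proof.* A singular $B$ satisfies $BS=BS_0\subset S_0$, because $Bo=0$ in the case of G₂.

Suppose that equality always holds in (3). The first factor does not vanish identically on $\Lambda\times\Lambda$. By Zariski density and irreducibility of the null cone, the second factor does. So for $s\in\Lambda$ the null spinor $dBs$ is orthogonal to $S_0$, and is therefore zero. Thus $dBS_0=0$. If $B$ is singular, this says that $d\in E(B)$.

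Suppose that $B$ is invertible. Then a multiple of $B^{-1}$ lies in $\mathcal B$, so $B\Lambda=\Lambda$. Hence the antisymmetric function $\langle s,t\rangle\langle ds,t\rangle$ is nonnegative on $\Lambda\times\Lambda$, and so vanishes there. The previous paragraph gives $dS_0=0$. This is impossible, since $d$ has rank at least 4 on $S$. ∎

### Averaging

We use positive semidefinite tensors $\omega=\sum s_a\otimes s_a$. Put $B\omega=\sum Bs_a\otimes Bs_a$. For a second such tensor $\omega'=\sum t_b\otimes t_b$, put
$$\omega\times\omega'=\sum_{a,b}\langle s_a,t_b\rangle\, s_a\times t_b\in V .$$
This expression is bilinear in $(\omega,\omega')$ and $H$-equivariant.

Choose a finite set $A\subset\Lambda$ such that every quadratic form vanishing on $A$ vanishes on $\Lambda$. In particular $A$ spans $S_0$. Let $\omega_*=\sum_{s\in A}s\otimes s$. Call a tensor *spread* if it is a nonempty finite positive combination of the tensors $f\omega_*$, with $f\in\widetilde\Gamma$. By Lemma 3, if $(d,B)$ is positive and $\omega,\omega'$ are spread, then $B\omega\ne0$ and
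$$(d,\,B\omega\times\omega')\ge0,\quad\text{with strict inequality if } d\notin E(B).\tag{4}$$

Choose a compact set $\Omega\subset V$ with $\Gamma\Omega=V$. Choose a compactly supported continuous function $\chi\ge0$ that is positive on $\Omega$. Put
$$\omega_y=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}y)\,g_\gamma\omega_*,$$
where $g_\gamma$ is either lift of $L(\gamma)$. This is a continuous field of spread tensors on $V$, and $\omega_{\gamma y}=g_\gamma\omega_y$.

Let $\mathcal Y$ be the compact space of pairs $(d,\omega)$ with $|d|=1$ and $\sum|s_a|^2=1$. Nonzero pairs are always rescaled to lie in $\mathcal Y$. The set
$$\mathcal W=\{(d,B\omega_x): (d,B)\text{ positive},\ x\in\Omega\}\subset\mathcal Y$$
is compact and $\widetilde\Gamma$-invariant. By Proposition 2,
$$\text{every neighbourhood of }\mathcal W\text{ contains }(y/|y|,\omega_y)\text{ for all large }|y|.\tag{5}$$

Put $E(\omega)=\{v:vs_a=0\text{ for all }a\}$. On $\mathcal W$ we have $E(B\omega_x)=E(B)\neq0$. The space $E(\omega)$ varies continuously on any set where its dimension is constant.

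## 4. A topological lemma

For $Z\in\mathrm{Hom}(N,P)$ and $z\in P$, let $\det(Z|z)$ be the determinant of $(Zn_1,Zn_2,Zn_3,z)$ in the basis $(p_1,p_2,p_3,p_0)$. It does not depend on the adapted frame. Write $Z^T$ for the Euclidean transpose. For $y\in V\setminus0$, call the pair $(y,Z)$ *bad* if
$$Zy_N=0,\qquad Z^Ty_P=0,\qquad\det(Z|y_P)\le0 .$$
This is a closed condition.

**Lemma 4.** *Let $\Sigma$ be a closed oriented 6-manifold. Let $y:\Sigma\to\mathbb S^6$ have nonzero degree, and let $Z:\Sigma\to\mathrm{Hom}(N,P)$ be continuous. Then $(y,Z)$ is bad at some point.*

*Proof.* Suppose not. Consider
$$X=Zy_N-Z^Ty_P\in V,\qquad Y=(y_N,\ Z^Ty_P)\in N\oplus N.$$
Since $X\cdot y=0$, the map $X$ is a section of $y^*T\mathbb S^6$. We regard $Y$ as a section of the trivial bundle with fibre $N\oplus N$.

At a zero of $X$ we have $\det(Z|y_P)>0$. So $Z$ is injective there, and $y_N=0$. Hence $X$ and $Y$ have the same zero set $O$.

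Let $I(a,b)$ be the Euclidean projection of $Za-b$ to $T_y\mathbb S^6$. This is a bundle map with $I(Y)=X$. On $O$ we have $T_y\mathbb S^6=ZN\oplus N$, so $I$ is an isomorphism near $O$. Its orientation sign is the same at all points of $O$, because $\det(Z|y)>0$ there.

By excision, the relative Euler classes of $X$ and $Y$ in $H^6(\Sigma,\Sigma\setminus O)$ agree up to a global sign. But the Euler numbers of the two bundles are $2\deg y$ and $0$. ∎

## 5. Forcing limits with one unbounded singular value

For a normalized tensor $\omega=\sum s_a\otimes s_a$, define $M\in\mathrm{Hom}(N,P)$ by
$$(Mn)\cdot p=\sum_a(pn\,s_a)\cdot s_a.$$
For unit vectors $p$ and $n$, the operator $pn$ is a symmetric involution with fixed space $\ker(p-n)$. So $(Mn)\cdot p\le1$, with equality exactly when $p-n\in E(\omega)$. Choose an adapted frame in which
$$Mn_i=\tau_ip_i,\qquad 1\ge\tau_1\ge\tau_2\ge\tau_3\ge0.$$
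Then $E(\omega)$ is spanned by those $e_i$ with $\tau_i=1$.

Fix a second tensor $\omega'$ and a number $\kappa\in(0,1)$. Put $\nu=\omega\times\omega'$, and write $\nu_P=\sum_{i=0}^3\nu_ip_i$. Let $M_\kappa$ have the same singular vectors as $M$, with singular values $m_i=\max(\tau_i-\kappa,0)$.

Define $Z$ to be the sum of $M_\kappa$ and the Euclidean gradient at $M_\kappa$ of the function $\det(\,\cdot\,|\nu_P)$. Then $Z$ is independent of the frame and continuous in $(\omega,\omega',\kappa)$. Explicitly, for $\{i,j,k\}=\{1,2,3\}$,
$$Zn_i=(m_i+m_jm_k\nu_0)\,p_i-m_jm_k\nu_i\,p_0.\tag{6}$$

A *parameter* is a triple $\rho=(c,\omega',\kappa)$ with $c\in H$, $\omega'$ spread and $\kappa\in(0,1)$. Given $(d,\omega)\in\mathcal Y$, apply the construction above to $c^{-1}\omega$ (normalized) and $c^{-1}\omega'$. Call $(d,\omega)$ *$\rho$-bad* if $(c^{-1}(d),Z)$ is bad. Call $\rho$ *admissible* if
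$$\det(M|\nu_P)=\tau_1\tau_2\tau_3\nu_0>0$$
at every point of $\mathcal W$ where $\tau_3>\kappa$.

At a point of $\mathcal W$ with $\tau_3=1$, we have $c^{-1}\omega=s\otimes s$ with $s\in S_{+++}$. So $p_0s=s$. Writing $c^{-1}\omega'=\sum t_b\otimes t_b$, we get $\nu_0=\sum_b\langle s,t_b\rangle^2>0$. By compactness, if $(c,\omega')$ ranges over a compact set, then all $\kappa$ close enough to 1 give admissible parameters.

Increasing $\kappa$ preserves admissibility. Also $H$ is connected, and the spread tensors form a convex cone. Hence *the admissible parameters form a nonempty path connected set.*

The group $\widetilde\Gamma$ acts on this set by $f\rho=(fc,f\omega',\kappa)$. The element $f$ maps the $\rho$-bad points of $\mathcal W$ onto the $f\rho$-bad points.

**Lemma 5.** *Let $\rho$ be admissible, and let $(d,\omega)\in\mathcal W$ be $\rho$-bad. Then $E=E(\omega)$ is a line, and $d\in E^\perp\setminus E$.*

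*Proof.* After conjugating by $c$, we may assume $c=1$. By (4), $(d,\nu)\ge0$. We will use the following observation twice.

(∗) If some $z\in\ker Z^T$ satisfies $\det(Z|z)>0$ and $(z,\nu)>0$, then $(d,Z)$ is not bad.

Indeed, $Z$ is then injective, so badness would make $d$ a negative multiple of $z$. This contradicts $(d,\nu)\ge0$.

*Step 1: $m_3=0$.* Otherwise $\nu_0>0$ by admissibility. So all the numbers $a_i=m_i+m_jm_k\nu_0$ are positive. By (6), the vector
$$z=p_0+\sum_i \frac{m_jm_k\nu_i}{a_i}\,p_i$$
spans $\ker Z^T$. Since $\det(Z|p_0)=a_1a_2a_3>0$ and $z\cdot p_0>0$, we have $\det(Z|z)>0$. Also $(z,\nu)=\nu_0+\sum_i m_jm_k\nu_i^2/a_i>0$. This contradicts (∗).

Thus $\dim E\in\{1,2\}$, and (6) becomes
$$Zn_1=m_1p_1,\qquad Zn_2=m_2p_2,\qquad Zn_3=m_1m_2(\nu_0p_3-\nu_3p_0).$$
For $i\le\dim E$ we have $m_i>0$, so badness makes $d$ orthogonal to $p_i$ and $n_i$. Hence $d\in E^\perp\setminus E$.

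*Step 2: $\dim E\neq2$.* Suppose that $\dim E=2$. Then $d$ lies in $W=\operatorname{span}(p_0,p_3,n_3)$. Let $\bar\nu$ be the orthogonal projection of $\nu$ to $W$. By the strict inequality in (4), $\bar\nu\ne0$.

The $s_a$ lie in the plane $S_{+++}\oplus S_{++-}$. On this plane $W$ acts as the space of traceless matrices, with $(w,w')=\frac12\operatorname{tr}(ww')$. Consider the following endomorphism of the plane:
$$R=\sum_{a,b}s_a\langle s_a,t_b\rangle\langle\cdot,t_b\rangle .$$
For $w\in W$ we have $(\nu,w)=\operatorname{tr}(wR)$. So $\bar\nu$ acts as $2R-\operatorname{tr}R$.

The matrix $R$ is the product of the positive semidefinite matrices representing $\sum s_a\otimes s_a$ and $\sum\langle\cdot,t_b\rangle^2$. Its eigenvalues are therefore real. Since $\bar\nu^2=q(\bar\nu)$, it follows that $q(\bar\nu)\ge0$.

As $\bar\nu\neq0$, its $P$-component $z=\nu_0p_0+\nu_3p_3$ is nonzero. This vector lies in $\ker Z^T$, and it satisfies $(z,\nu)=|z|^2$ and $\det(Z|z)=m_1^2m_2^2|z|^2$. This contradicts (∗). ∎

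The next proposition is a continuation argument of Leray–Schauder type.

**Proposition 6.** *Let $\rho_\theta$, $0\le\theta\le1$, be a path of parameters. Then the compact set*
$$\mathcal X=\{(w,\theta)\in\mathcal W\times[0,1]: w\text{ is }\rho_\theta\text{-bad}\}$$
*has a connected component that meets every level of $\theta$.*

*Proof.* Otherwise no component meets both $\theta=0$ and $\theta=1$. In a compact Hausdorff space, components and quasi-components coincide. So $\mathcal X$ is a disjoint union of compact sets $\mathcal X_0$ and $\mathcal X_1$, where $\mathcal X_0$ misses $\theta=1$ and $\mathcal X_1$ misses $\theta=0$.

Choose a continuous function $\varphi$ on $\mathcal Y\times[0,1]$ that equals $i$ on $\mathcal X_i\cup(\mathcal Y\times\{i\})$, for $i=0,1$. The points $(w,\theta)$ with $w$ $\rho_\theta$-bad and $\frac14\le\varphi\le\frac34$ form a compact set disjoint from $\mathcal W\times[0,1]$. By (5), for large $r$ this set is disjoint from the image of
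$$\iota:\mathbb S^6\times[0,1]\to\mathcal Y\times[0,1],\qquad (d,\theta)\mapsto((d,\omega_{rd}),\theta).$$

Approximate $\varphi\circ\iota$ within $\frac18$ by a smooth function. Let $\Sigma$ be a regular level set of this function, with value in $(\frac38,\frac58)$. Then $\iota(\Sigma)$ contains no bad point. Moreover $\Sigma$ is a closed oriented hypersurface homologous to $\mathbb S^6\times\{0\}$.

Let $c_\theta$ be the first entry of $\rho_\theta$. The map $(d,\theta)\mapsto c_\theta^{-1}(d)/|c_\theta^{-1}(d)|$ is homotopic to the projection to $\mathbb S^6$, so it has degree one on $\Sigma$. This contradicts Lemma 4. ∎

**Proof of Theorem A for G₂.** Apply Proposition 6 to a constant admissible path. By Lemma 5, there is a positive pair $(d,B)$ with $\dim E(B)=1$. Then $BS$ is a 4-dimensional isotropic subspace of the nondegenerate 7-dimensional space $S_0$. This is impossible. ∎

## 6. The case of SO(4,3)

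From now on $S_0=S$, and $\widetilde\Gamma$ is Zariski dense in $\mathrm{Spin}(4,3)$. Let
$$\mathcal D=\{(d,B)\text{ positive}:\ \dim E(B)=1,\ \ d\in E(B)^\perp\setminus E(B)\}.$$
By Lemma 3, the condition $\dim E(B)=1$ is open among positive pairs. So $\mathcal D$ is locally compact. We will show that few null lines $E(B)$ occur in $\mathcal D$.

### 6.1. An opposite sign lemma near the diagonal

**Lemma 7.** *Let $\Xi\in\mathfrak h\setminus0$, $b\in\mathbb R$ and $G\in\mathbb R_{>0}H$. Put $\Phi(s,t)=\langle s,(\Xi+b)t\rangle$. If a bilinear form $\Psi$ satisfies $\Phi\Psi\ge0$ on $G\Lambda\times G\Lambda$, then $\Psi(s,s)=0$ for every null spinor $s$.*

*Proof.* Pulling back both forms by $G$, we may assume $G=1$. Suppose that the conclusion fails.

Let $s_1,s_2$ be eigenvectors of $h_0$ corresponding to the signs $+++$ and $++-$. Their eigenvalues have the largest and second largest moduli, and all other moduli are strictly smaller. Also $\langle s_1,s_1\rangle=\langle s_1,s_2\rangle=0$.

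Consider the regular functions
$$f\mapsto\Psi(fs_1,fs_1),\qquad f\mapsto\langle fs_1,\Xi fs_2\rangle$$
on $H$. The first is nonzero by transitivity on null lines. The second is nonzero because the conjugates of $\Xi$ span the simple algebra $\mathfrak h$, and $e_{-1}e_{-2}\in\mathfrak h$ maps $S_{++-}$ onto $S_{---}$. So both functions are nonzero at some $f\in\widetilde\Gamma$. Replacing $h_0$ by $fh_0f^{-1}$, we may assume
$$\Psi(s_1,s_1)\ne0,\qquad a:=\langle s_1,\Xi s_2\rangle\ne0.$$

Choose $t\in\Lambda$ whose $s_1$- and $s_2$-coordinates in the eigenbasis are nonzero. Suitable multiples $t_n\in\Lambda$ of $h_0^nt$ have the form $t_n=s_1+\eta_n(s_2+o(1))$, with $0\ne\eta_n\to0$. Since $\Xi$ is skew-adjoint,
$$\Phi(s_1,t_n)=\eta_n(a+o(1)),\qquad\Phi(t_n,s_1)=\eta_n(-a+o(1)).$$
These two numbers eventually have opposite signs. But $\Psi(s_1,t_n)$ and $\Psi(t_n,s_1)$ have the same nonzero limit. This contradicts $\Phi\Psi\ge0$. ∎

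### 6.2. Local coordinates

Fix $(d,B)\in\mathcal D$ and an adapted frame with $E(B)=\mathbb Re_1$. Write $e=e_{-1}$ and $W=\{e_1,e\}^\perp$. The space $W$ has signature $(3,2)$. Let $\bar d\ne0$ be the $W$-component of $d\in\mathbb Re_1\oplus W$.

Let $S^\pm$ be the eigenspaces of $p_1n_1$, with projections $\pi^\pm$. They are isotropic and preserved by $W$. We have $S^+=\ker e_1$ and $S^-=\ker e$.

For $w\in W$, put $u(w)=1+ew\in H$. Then $u(w)u(w')=u(w+w')$, and $u(w)$ sends $e_1$ to $e_1-4w$ modulo $\mathbb Re$. So $w$ is a coordinate on the space of null lines near $\mathbb Re_1$.

Let $C\in\mathcal B$ be close to $B$. It has a normalized Cartan decomposition $k\,(a_\mu/\|a_\mu\|)\,k'$, in which $\mu_2,\mu_3$ are bounded and $\mu_1$ is large or infinite. Define $\sigma(C)$ and $w(C)$ by
$$\sigma(C)=e^{-\mu_1},\qquad k(\mathbb Re_1)=u(w(C))(\mathbb Re_1).$$
The space $kS^+$ is spanned by the four leading singular directions of $C$. Hence $w(C)$ is well defined and continuous, and $w(B)=0$. We have $\sigma(C)=0$ exactly when $C$ is singular. In that case $w(C)$ is the coordinate of $E(C)$.

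Put $D_\sigma=\pi^++\sigma\pi^-$. We claim that
$$C=u(w(C))\,D_{\sigma(C)}\,G,\quad\text{with $G$ in a fixed compact subset of }\mathbb R_{>0}H.\tag{7}$$
Indeed, $b=u(-w(C))k$ is a bounded element of $H$ preserving $S^+$. So $bD_\sigma=D_\sigma b_\sigma$, where $b_\sigma$ is obtained by multiplying the off-diagonal block of $b$ by $\sigma$. We have $b_\sigma\in H$, by conjugation if $\sigma>0$ and by continuity if $\sigma=0$. The remaining factors of the Cartan decomposition lie in a compact subset of $\mathbb R_{>0}H$. This proves (7).

For $z\in W$ and $\sigma\in\mathbb R$, put
$$T(z,\sigma)=\pi^-u(z)D_\sigma=ez+\sigma\pi^- .$$
Note that $T(z,\sigma)=\Xi+\sigma/2$, where $\Xi=ez-\frac\sigma2p_1n_1\in\mathfrak h$. The element $\Xi$ is nonzero unless $(z,\sigma)=0$.

**Lemma 8.** *If $\langle\bar ds,T(z,\sigma)s\rangle=0$ for every null spinor $s$, then $z\in\mathbb R\bar d$ and $\sigma=0$.*

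*Proof.* The form $\beta(s,t)=\langle s,et\rangle$ is symplectic on $S^+$, and the elements of $W$ are self-adjoint for it. Every $s\in S^+$ is null, so
$$0=\beta(\bar ds,zs)=\tfrac12\beta(s,[\bar d,z]s).$$
The bilinear form $\beta(s,[\bar d,z]t)$ is symmetric, so $[\bar d,z]=0$ on $S^+$. The simple algebra $\bigwedge^2W\cong\mathfrak{so}(3,2)$ acts faithfully on $S^+$. Therefore $z\in\mathbb R\bar d$.

It follows that $\langle\bar ds,ezs\rangle=0$ for every $s\in S$. The hypothesis now says that $\sigma\langle\bar ds^+,s^-\rangle=0$ whenever $s^\pm\in S^\pm$ and $\langle s^+,s^-\rangle=0$. If $\sigma\ne0$, then $\bar d$ acts on $S^+$ as a scalar. Faithfulness then gives $\bar d\wedge w=0$ for all $w\in W$, contradicting $\bar d\ne0$. ∎

The next lemma says that $B$ can be approached in only one direction, and that this direction is not null.

**Lemma 9.**

(a) *Let $(d_j,B_j)\to(d,B)$ in $\mathcal D$, and let $C_j\to B$ in $\mathcal B$. Put $z_j=w(C_j)-w(B_j)$ and $\sigma_j=\sigma(C_j)$, and suppose $(z_j,\sigma_j)\ne0$. Then every limit point of $(z_j,\sigma_j)/(|z_j|+\sigma_j)$ equals $(\pm\bar d/|\bar d|,\,0)$.*

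(b) *$q(\bar d)\ne0$.*

*Proof.* (a) Write $C_j=u(w(C_j))D_{\sigma_j}G_j$ as in (7). Pass to a subsequence along which $G_j\to G$ and the normalized pairs tend to $(z,\sigma)$. Then $B=\pi^+G$.

The maps $B_j'=u(-w(B_j))B_j$ have image $S^+$ and tend to $B$. The image of $d_j$ under $u(-w(B_j))$ lies in $e_1^\perp$. So it acts on $S^+$ through its $W$-component $\bar d_j$, and $\bar d_j\to\bar d$.

For $s,t\in\Lambda$, apply (3) for the pair $(d_j,B_j)$ to $s$ and $C_jt\in\Lambda$. Since $S^+$ is isotropic, we obtain
$$\langle B_j's,\ T(z_j,\sigma_j)G_jt\rangle\ \langle\bar d_jB_j's,\ T(z_j,\sigma_j)G_jt\rangle\ \ge0.\tag{8}$$
Divide each factor by $|z_j|+\sigma_j$ and pass to the limit. Since $T(z,\sigma)$ takes values in the isotropic space $S^-$, the projection $\pi^+$ can be dropped. This gives
$$\langle s,T(z,\sigma)t\rangle\,\langle\bar ds,T(z,\sigma)t\rangle\ge0\qquad(s,t\in G\Lambda).$$
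Lemmas 7 and 8 now give $z\in\mathbb R\bar d$ and $\sigma=0$.

(b) Suppose that $q(\bar d)=0$. Use (8) with the constant sequence $(d_j,B_j)=(d,B)$, and with $C_j=g_j/\|g_j\|\to B$ for some $g_j\in\widetilde\Gamma$. Then $\sigma_j>0$.

Since $\bar d e\bar d=0$, the second factor of (8) is unchanged when $z_j$ is replaced by its component $z_j'$ Euclidean-orthogonal to $\bar d$. Divide the first factor by $|z_j|+\sigma_j$ and the second by $|z'_j|+\sigma_j$. Along a subsequence we get
$$\langle s,T(z,\sigma)t\rangle\,\langle\bar ds,T(z',\sigma')t\rangle\ge0\qquad(s,t\in G\Lambda),$$
where $(z,\sigma)\neq0$, $(z',\sigma')\ne0$ and $z'\cdot\bar d=0$. Lemmas 7 and 8 give $z'\in\mathbb R\bar d$ and $\sigma'=0$. So $(z',\sigma')=0$, a contradiction. ∎

### 6.3. End of the proof

**Proposition 10.** *Let $\mathcal K\subset\mathcal D$ be compact. Then the compact set of null lines $E(\mathcal K)=\{E(B):(d,B)\in\mathcal K\}$ is totally disconnected and contains no $\widetilde\Gamma$-orbit.*

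*Proof.* Fix $(d,B)\in\mathcal D$ and a linear form $\ell$ on $W$ with $\ell(\bar d)\ne0$. By Lemma 9(a), we can choose a compact neighbourhood $U$ of $(d,B)$ in $\mathcal D$ and an open set $U'\subset\mathcal B$ containing its projection, with the following property. For $(d',B')\in U$ and $C\in U'$,
$$\ell(w(C))=\ell(w(B'))\ \Longrightarrow\ w(C)=w(B')\text{ and }\sigma(C)=0.\tag{9}$$

By (9), the function $\ell\circ w$ identifies $E(U)$ homeomorphically with a compact set $J\subset\mathbb R$. Every $B'$ occurring in $U$ is a limit of invertible elements $C\in U'$. For such $C$ we have $\sigma(C)>0$, so $\ell(w(C))\notin J$ by (9). Hence $J$ has empty interior, and $E(U)$ is zero-dimensional.

Finitely many such sets $U$ cover $\mathcal K$. A finite union of compact zero-dimensional subsets of a metric space is zero-dimensional [HW, Chapter II]. So $E(\mathcal K)$ is totally disconnected.

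Suppose that $E(\mathcal K)$ contains an orbit. Let $v_1,v_2\in V$ be eigenvectors of $h_0$ for its two eigenvalues of largest modulus. They span an isotropic plane. By Zariski density, the orbit contains a line whose $v_1$- and $v_2$-coordinates are nonzero. The images of this line under $h_0^n$ have the form
$$E_n=\mathbb R\big(v_1+\eta_n(v_2+o(1))\big),\qquad0\ne\eta_n\to0.$$

Choose $(d_n,B_n)\in\mathcal K$ with $E(B_n)=E_n$. Pass to a subsequence converging to some $(d,B)\in\mathcal K$. Then $E(B)=\mathbb Rv_1$. In the coordinates at $(d,B)$, the lines $\mathbb Rw(B_n)$ converge to the line spanned by the $W$-component of $v_2$. This line is null.

Apply Lemma 9(a) to the constant sequence $(d,B)$ and to $C_n=B_n$. It shows that this null line is $\mathbb R\bar d$. This contradicts Lemma 9(b). ∎

**Proof of Theorem A for SO(4,3).** Fix an admissible parameter $\rho$. Let $\mathcal K$ be the set of positive pairs $(d,B)$ such that $(d,B\omega_x)$ is $\rho$-bad for some $x\in\Omega$. This set is compact, and it lies in $\mathcal D$ by Lemma 5.

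Let $F\subset\widetilde\Gamma$ be finite. Choose a path $\rho_\theta$ of admissible parameters that passes through $f\rho$ for every $f\in F$. Let $\mathcal K'$ be the set of positive pairs $(d,B)$ such that $(d,B\omega_x)$ is $\rho_\theta$-bad for some $x\in\Omega$ and some $\theta$. This is again a compact subset of $\mathcal D$.

Consider the connected component given by Proposition 6. On it, $E(\omega)$ is a continuous function with values in $E(\mathcal K')$. By Proposition 10, this function is constant. Since the component meets every level of $\theta$, the constant value lies in $f(E(\mathcal K))$ for every $f\in F$.

Thus the compact sets $f(E(\mathcal K))$, for $f\in\widetilde\Gamma$, have the finite intersection property. Their intersection is a nonempty $\widetilde\Gamma$-invariant subset of $E(\mathcal K)$. This contradicts Proposition 10. ∎

## 7. Proof of Theorem B

### 7.1. Orthogonal linear part

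By the results recalled in §1, it suffices to treat signature $(4,3)$. Suppose that $\Gamma$ is not virtually solvable. After passing to finite index, $\Gamma$ is torsion-free and its Zariski closure $G$ is Zariski connected. Choose the origin to be fixed by a maximal reductive subgroup of $G$. Let $G_s$ be the semisimple part of that subgroup.

Put $\Delta=\Gamma\cap\mathrm{Rad}(G)$. Let $U$ be the unipotent radical of the Zariski closure of $\Delta$. It is normal in $G$. We use the following results from [To, §2 and Theorems 1.2, 4.5].

1. $G$ is transitive on $V$, and $G_s$ has a simple factor of real rank at least 2.
2. $\Gamma/\Delta$ acts properly discontinuously and cocompactly on $\bar V=U\backslash V$, which is homeomorphic to a Euclidean space.
3. $\Gamma/\Delta$ is discrete in $G/\mathrm{Rad}(G)$, and $\dim\bar V$ is at most the dimension of the symmetric space of $G_s$.
4. The action of $G_s$ on $\bar V$ is equivalent to its linear action on $V/T$, where $T$ is the tangent space at $0$ to the orbit $U0$.
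5. The Auslander conjecture holds in dimension at most 5.

We need two consequences.

**(i) $G_s$ acts nontrivially on $V/T$.** Otherwise, by (4), $G$ would act on $\bar V$ through a virtually solvable quotient. By (2), $\Gamma$ would then be virtually solvable.

**(ii) If $T$ is $L(G)$-invariant, or has an $L(G)$-invariant complement, then $G$ acts affinely on $\bar V$.** Suppose first that $T$ is invariant. By normality and transitivity, the $U$-orbits are the cosets of $T$. So $\bar V=V/T$.

Now let $T'$ be an invariant complement. Then $U$ has an open orbit in the affine space $V/T'$. Unipotent orbits are closed, so $U$ is transitive on $V/T'$. The map $U0\to V/T'$ is a covering, hence a bijection. By normality, the same holds for every $U$-orbit. So $\bar V$ is identified with $T'$. An element $g\in G$ acts on it as the affine map $ug$, where $u\in U$ is chosen so that $ugT'=T'$.

We now list the possible groups $G_s$. A simple factor of real rank at least 2 is absolutely simple, since $\mathfrak{so}_7(\mathbb C)$ has rank 3. The orthogonal representations of dimension 7 give the following possibilities.

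| Factor | Decomposition of $V$ |
|---|---|
| $\mathfrak{so}(4,3)$ or split $\mathfrak g_2$ | $7$ |
| $\mathfrak{so}(3,3)$ or $\mathfrak{so}(4,2)$ | $6+1$ |
| $\mathfrak{so}(3,2)$ | $5+1+1$ |
| $\mathfrak{sl}_3(\mathbb R)$ | $3+1+3^*$ |

In each case the centralizer of the factor in $\mathfrak{so}(4,3)$ is abelian. So the factor is the whole Lie algebra of $G_s$.

*Case $7$.* Here $L(G)=G_s$, which is excluded by Theorem A.

*Case $6+1$.* Let $W$ be the 6-dimensional summand. Since $\mathfrak{so}(W)$ is a maximal subalgebra of $\mathfrak{so}(4,3)$, we have $L(G)=\mathrm{SO}(W)$. So $\Gamma$ acts on $V/W$ by translations, and $[\Gamma,\Gamma]$ preserves $W$. The linear part of $[\Gamma,\Gamma]$ is Zariski dense in $\mathrm{SO}(W)$. Since $\dim W$ is even, some element of $[\Gamma,\Gamma]$ has no eigenvalue 1 on $W$. This nontrivial element has a fixed point, a contradiction.

*Case $5+1+1$.* Let $W$ be the 5-dimensional summand. The symmetric space has dimension 6, so (3) and (i) give $0\ne T\subset W^\perp$. By complete reducibility, every vector of $T$ is the translation part of a $G_s$-invariant element of $\mathrm{Lie}(U)$. The linear part of such an element is nilpotent and lies in $\mathfrak{so}(W^\perp)$, so it is zero. Thus $T$ is the translation subgroup of $U$, and it is $L(G)$-invariant.

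By (ii) and (5), $\dim V/T=6$. So $\Gamma/\Delta$ has virtual cohomological dimension 6. By (3), it is a cocompact lattice in a group locally isomorphic to $\mathrm{SO}(3,2)$. The first cohomology of such a lattice vanishes in every finite-dimensional real representation [M91, Chapter IX]. Hence its affine action on $V/T$ has a fixed point, contradicting (2).

*Case $3+1+3^*$.* Write $V=\xi\oplus\mathbb R\oplus\xi'$, with $\xi$ and $\xi'$ isotropic. These three summands are pairwise non-isomorphic.

We claim that $L(G)$ preserves $\xi$ or $\xi'$. This is clear if $L(G)$ is reductive. Otherwise, let $F$ be the fixed space of its unipotent radical. Then $F\cap F^\perp$ is a nonzero invariant isotropic subspace, so it equals $\xi$ or $\xi'$.

We may therefore assume that $\xi$ and $\xi^\perp=\xi\oplus\mathbb R$ are invariant. The symmetric space has dimension 5. By (3) and (i), $T$ is one of
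$$\xi,\qquad\xi\oplus\mathbb R,\qquad\xi',\qquad\xi'\oplus\mathbb R.$$
The first two are invariant, and the last two have invariant complements. By (ii) and (5), $\Gamma/\Delta$ is virtually solvable. Hence so is $\Gamma$, a contradiction.

### 7.2. Irreducible linear part

Let $J$ be the Zariski identity component of the Zariski closure of $L(\Gamma)$. Since 7 is prime, Clifford's theorem shows that $J$ is either diagonalizable or irreducible. In the first case $\Gamma$ is virtually solvable.

In the second case $J$ is absolutely irreducible, because the dimension is odd. Its derived group is simple, because the dimension is prime. So the derived group has complex type $\mathrm{SL}_7$, $\mathrm{SO}_7$, $G_2$ or $\mathrm{PSL}_2$.

A torsion-free subgroup of finite index in $\Gamma$ acts freely, so every element of $J$ has eigenvalue 1. This rules out both a central torus and the type $\mathrm{SL}_7$. In the remaining cases $J$ preserves a nondegenerate quadratic form, and §7.1 applies to a subgroup of finite index in $\Gamma$. ∎
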